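\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\title{\textbf{Shortest solutions of the Tower of Hanoi}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\maketitle

\begin{abstract}
In 1941 Frame and Stewart described a way to transfer a tower of $n$ disks in the Tower of Hanoi with $k$ pegs. We prove
that their solution is a shortest one for all $k$ and $n$, which settles the Frame--Stewart conjecture. More generally,
we find the least length of a sequence of moves that moves each of $n$ disks, starts on at most $p$ pegs and ends on at
most $q$ pegs. Applications are given to distances in Hanoi graphs and to contraction in Hanoi Towers groups.\\

\noindent \textbf{Mathematics Subject Classification 2020}: 05C12, 20E08, 68R10

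\vspace{0.1cm}\noindent \textbf{Keywords}: Tower of Hanoi, Frame--Stewart conjecture, Schreier graph, automaton group.
\end{abstract}

\section{Introduction}

In the Tower of Hanoi, $n$ disks of different sizes are stacked on $k\geq 3$ pegs. A move carries the top disk of one peg
to another peg, and no disk may ever rest on a smaller one. The task is to transfer a tower of $n$ disks from one peg to
another in as few moves as possible. For three pegs the answer is $2^n-1$. The case of four pegs goes back to H.~Dudeney
\cite{Dudeney}.

For arbitrary $k$, J.~S.~Frame \cite{Frame} and B.~M.~Stewart \cite{Stewart} proposed recursive strategies of equal
length (see \cite{KMP}). In Stewart's version one transfers the $h$ smallest disks to a spare peg, transfers the other
$n-h$ disks with the remaining $k-1$ pegs, and finally puts the $h$ smallest disks on top of them; the number $h$ is
chosen in the best possible way. Neither author proved that a solution of some other shape cannot be shorter. This
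assertion became known as the \textit{Frame--Stewart conjecture}. Its history is told in the book \cite{HKP}.

The first general lower bound is due to M.~Szegedy \cite{Szegedy}, who found the order of magnitude of the logarithm of
the optimal length. X.~Chen and J.~Shen \cite{ChenShen} determined this logarithm asymptotically. T.~Bousch \cite{Bousch}
proved the conjecture for four pegs, and C.~Grosu \cite{Grosu} used his theorem to improve the lower bound for more pegs.
For every $k\geq 5$ these bounds fall short of the conjectured value by a factor that is unbounded in $n$, and as far as
we know the conjecture has remained open for each such $k$. We prove it in full.

\begin{theorem}\label{thm_main}
The Frame--Stewart solution is optimal for all $k\geq 3$ and $n\geq 1$. Explicitly, let $L\geq 0$ be the least integer
with $n\leq\binom{k-2+L}{L}$. Then the least number of moves that transfers a tower of $n$ disks from one of $k$ pegs to
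another is
\[
\Phi(k,n)=2^Ln-\sum_{t=0}^{L-1}2^t\binom{k-2+t}{t}.
\]
\end{theorem}

Our proof resembles the weak contraction argument of I.~Bondarenko \cite{Bondarenko} (see also \cite{BondarenkoWP}).
R.~Grigorchuk and Z.~\v{S}uni\'{c} \cite{GS} modeled the game by an automaton group, so that a sequence of moves becomes a
word in the generators. To bound the growth of the Schreier graphs of this group, Bondarenko cuts a word into blocks that
leave some peg untouched, treats each block as a word for fewer pegs, and finishes after logarithmically many rounds of
halving. We also use blocks on fewer pegs and rounds of halving, but without losses. The new ingredient is that the place of the cut depends on the
disk. Every sequence of moves then yields a left and a right family of blocks, each with one block on $k-j$ pegs for
$j=0,\ldots,k-2$, and the two families share only the moves of disks that move exactly once.

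Two ideas are borrowed. The passage to sequences in which every disk moves, and the use of an idle small disk to
eliminate a peg in one half of such a sequence, appeared earlier in \cite{Szegedy} and were developed in
\cite{ChenShen,Grosu}. Affine lower bounds with a parameter $2^L$ are used in \cite{Bousch}. No result of these papers is
needed in our proofs.

In Section~\ref{sec_general} we extend Theorem~\ref{thm_main} to sequences that start and end on several pegs
(Theorem~\ref{thm_general}). Section~\ref{sec_examples} contains three applications: the exact value of the quantity
introduced by Szegedy, which Grosu computed for $k\leq 4$; the distances between natural subgraphs of Hanoi graphs; and a
sharp form of contraction for Hanoi Towers groups.

\section{Hanoi graphs and Frame--Stewart numbers}

This section fixes the notation and recalls the classical upper bound.

\vspace{0.2cm}\textbf{Configurations and moves.} Let $X$ be a set of $k\geq 2$ \textit{pegs}, usually
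$\{1,2,\ldots,k\}$, and let $D$ be a finite set of \textit{disks}, linearly ordered by size. A \textit{configuration} is
a map $D\rightarrow X$. It is a \textit{tower} if it takes at most one value. A \textit{move} takes one disk $d$ from its
peg $x$ to a peg $y\neq x$. The move is \textit{legal} if no disk smaller than $d$ is on $x$ or on $y$. Note that the
positions of the larger disks play no role here. For $D=\{1,\ldots,n\}$ the configurations are the words in $X^n$, and
the legal moves are the edges of the \textit{Hanoi graph} $H_n^{(k)}$.

\vspace{0.2cm}\textbf{Plays.} A \textit{play} $P$ consists of an initial configuration and a sequence of legal moves,
made at times $1,2,\ldots,|P|$. The number $|P|$ is its \textit{length}. A play remains a play if we reverse the time, or
if we delete some disks together with their moves. As in \cite{Grosu}, a play is \textit{essential} if each of its disks
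moves at least once. The play without disks is allowed, and it is essential.

For an integer $L\geq 0$ and a play $P$ with $n$ disks put
\[
E_L(P)=2^Ln-|P|.
\]
Thus a disk that moves $m$ times contributes $2^L-m$ to $E_L(P)$. If $P$ is essential, then $E_0(P)\leq 0$.

\vspace{0.2cm}\textbf{Lists of powers of two.} Consider a nondecreasing list of numbers from $\{1,2,4,\ldots\}$ that has
exactly $N(t)<\infty$ terms not exceeding $2^t$, for every $t\geq 0$. If its $n$-th term is $2^L$, then the sum of its
first $n$ terms equals
\begin{equation}\label{eq_list}
2^Ln-\sum_{t=0}^{L-1}2^tN(t).
\end{equation}
Indeed, $2^s=2^L-\sum_{s\leq t<L}2^t$ for $s\leq L$, and all terms smaller than $2^L$ are among the first $n$. To
\textit{merge} several lists means to arrange all their terms, with repetitions, in nondecreasing order.

\vspace{0.2cm}\textbf{Frame--Stewart numbers.} For $k\geq 2$ and $t\geq 0$ put $c_k(t)=\binom{k-2+t}{t}$. Pascal's rule
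gives
\begin{equation}\label{eq_pascal}
\sum_{j=0}^{k-2}c_{k-j}(t)=c_k(t+1).
\end{equation}
Let $\sigma_k$ be the list with $N(t)=c_k(t)$. For example,
\[
\sigma_2=(1),\qquad \sigma_3=(1,2,4,8,\ldots),\qquad \sigma_4=(1,2,2,4,4,4,8,\ldots).
\]
Let $\Phi(k,n)$ be the sum of the first $n$ terms of $\sigma_k$; for $k=2$ it is defined only when $n\leq 1$. By
\eqref{eq_list} this agrees with the formula in Theorem~\ref{thm_main}.

Stewart's strategy transfers a tower of $n$ disks in $\Phi(k,n)$ moves. This is clear for $k=2$ and for $n=0$. Let $k\geq
3$ and $n\geq 1$. Since $c_k(0)=c_{k-1}(0)$ and $c_k(t)=c_k(t-1)+c_{k-1}(t)$ for $t\geq 1$, the list $\sigma_k$ is the
merge of the doubled list $2\sigma_k$ and the list $\sigma_{k-1}$. Suppose that $h$ of its first $n$ terms come from
$2\sigma_k$. The term $1$ is not one of them, so $h<n$, and
\[
\Phi(k,n)=2\Phi(k,h)+\Phi(k-1,n-h).
\]
The claim follows by induction on $k+n$. It remains to prove that no solution is shorter.

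\section{Proof of Theorem~\ref{thm_main}}\label{sec_proof}

We begin with the reason for the construction. Suppose that an essential play is cut into two parts at some moment. A
disk that moves $m'\geq 1$ times in the first part and $m''\geq 1$ times in the second contributes
$(2^{L-1}-m')+(2^{L-1}-m'')$ to $E_L$, which invites induction on $L$. A disk that is idle in one of the parts closes its
peg to all larger disks during that part, which invites induction on $k$. But the two parts may lose different pegs, and
estimating them separately is too wasteful. We will instead sort the disks by the number of pegs closed to them, and give
each disk its own cut.

Fix an essential play $P$ on $k\geq 2$ pegs. For a disk $d$, let $u(d)$ and $v(d)$ be its initial and final pegs, and let
$f(d)\leq \ell(d)$ be the times of its first and last moves. Define
\[
F(d)=\{v(e): e<d,\ \ell(e)<f(d)\},\qquad W(d)=\{u(e): e<d,\ f(e)>\ell(d)\}.
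\]
So $F(d)$ consists of the pegs on which a smaller disk has finished before $d$ starts, and $W(d)$ consists of the pegs on
which a smaller disk is still waiting when $d$ finishes. Reversal of time interchanges $u$ with $v$, the first move with
the last, and $F$ with $W$.

\begin{lemma}\label{lem_basic}
The following statements hold for all disks $d$ and $e$.
\begin{enumerate}
\item[(a)] The disk $d$ never occupies a peg from $F(d)\cup W(d)$. In particular, $|F(d)\cup W(d)|\leq k-2$.
\item[(b)] If $\ell(e)<f(d)$, then $v(e)\neq u(d)$.
\item[(c)] If $d\leq e$ and $f(d)\leq f(e)$, then $F(d)\subseteq F(e)$. If $d\leq e$ and $\ell(e)\leq\ell(d)$, then
$W(d)\subseteq W(e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Every peg from $F(d)\cup W(d)$ holds a disk smaller than $d$ at all times from $f(d)$ to $\ell(d)$. Hence no move of
$d$ starts or ends on such a peg. Since $d$ moves, it occupies at least two pegs, and each of them is involved in one of
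its moves.

(b) Suppose that $v(e)=u(d)=x$. At time $\ell(e)$ the disk $e$ arrives at $x$ while $d$ is there, so $e<d$. At time
$f(d)$ the disk $d$ leaves $x$ while $e$ is there, so $d<e$. This is a contradiction.

(c) This is immediate from the definitions.
\end{proof}

We assign to every disk $d$ two moments of time:
\begin{align*}
\lambda(d)&=\max\{f(e): e\geq d,\ |F(e)|=|F(d)|\},\\
\rho(d)&=\min\{\ell(e): e\geq d,\ |W(e)|=|W(d)|\}.
\end{align*}
A move of $d$ made at time $t$ is called \textit{left} if $t\leq\lambda(d)$, and \textit{right} if $t\geq\rho(d)$. The
first move of every disk is left, and its last move is right. Some moves may be neither.

The next lemma assembles the left moves into blocks. Each disk with $|F(d)|=j$ avoids $j$ pegs, but these pegs depend on
the disk. We show that they can be identified without creating an illegal move.

\begin{lemma}\label{lem_blocks}
Let $0\leq j\leq k-2$ and $D_j=\{d:|F(d)|=j\}$. There is an essential play $P_j$ on $k-j$ pegs, with the set of disks
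$D_j$, whose length is the total number of left moves of these disks. Two disks of $D_j$ start on the same peg in $P_j$
if and only if they do so in $P$.
\end{lemma}
\begin{proof}
We may assume that $D_j$ is nonempty. By Lemma~\ref{lem_basic}(c),
\begin{equation}\label{eq_equal}
F(d)=F(e)\quad\mbox{whenever}\quad d,e\in D_j,\ \ d\leq e,\ \ f(d)\leq f(e).
\end{equation}
Fix a set $Y$ of $k-j$ pegs. Going through $D_j$ from the largest disk to the smallest, choose bijections
\[
\varphi_d:X\setminus F(d)\rightarrow Y
\]
so that the bijections of any two consecutive disks of $D_j$ agree on the intersection of their domains. This is possible
because all domains have $k-j$ elements.

We claim that
\begin{equation}\label{eq_initial}
u(d)\notin F(e)\quad\mbox{and}\quad \varphi_e(u(d))=\varphi_d(u(d))\qquad\mbox{for all } d\leq e \mbox{ in } D_j.
\end{equation}
If $f(d)\leq f(e)$, then $u(d)\notin F(d)=F(e)$ by Lemma~\ref{lem_basic}(a) and \eqref{eq_equal}. If $f(e)<f(d)$, then
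every peg of $F(e)$ has the form $v(g)$ with $\ell(g)<f(e)<f(d)$, and it differs from $u(d)$ by Lemma~\ref{lem_basic}(b).
Thus $u(d)$ lies in the domain of $\varphi_e$ for every $e\geq d$ in $D_j$. Consecutive bijections agree at this peg, and
\eqref{eq_initial} follows.

Define $P_j$ as follows. A disk $d\in D_j$ starts on $\varphi_d(u(d))$. We perform the left moves of the disks from $D_j$
in their original order, replacing a move of $d$ from $x$ to $y$ by the move from $\varphi_d(x)$ to $\varphi_d(y)$. This
makes sense by Lemma~\ref{lem_basic}(a), and every disk moves. The assertion about initial pegs follows from
\eqref{eq_initial} with $e=\max D_j$. We have to check that the moves are legal.

Consider a left move of a disk $e\in D_j$, made in $P$ at time $t$ from $x$ to $y$. Let $d<e$ be a disk from $D_j$, and
let $z$ be its peg in $P$ at this time. Then $z\notin\{x,y\}$. We have $\lambda(d)\geq\lambda(e)\geq t$, so all previous
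moves of $d$ are left, and at the corresponding moment of $P_j$ the disk $d$ is on $\varphi_d(z)$. Since $\varphi_e$ is
injective, it suffices to show that $\varphi_e(z)$ is defined and equals $\varphi_d(z)$.

If $f(d)>t$, then $z=u(d)$ and we apply \eqref{eq_initial}. Suppose that $f(d)<t$. Take $h\in D_j$ with $h\geq e$ and
$f(h)=\lambda(e)$. Then $f(d)<f(h)$, so $F(d)=F(h)$ by \eqref{eq_equal}. Every disk $g\in D_j$ with $d\leq g\leq h$
satisfies at least one of the inequalities $f(d)\leq f(g)$ and $f(g)\leq f(h)$. In both cases \eqref{eq_equal} gives
$F(g)=F(d)$. The bijections of all these disks have the same domain, and therefore coincide. In particular,
$\varphi_e=\varphi_d$.
\end{proof}

Apply Lemma~\ref{lem_blocks} to the reversed play and reverse the resulting plays. For $0\leq i\leq k-2$ we obtain an
essential play $Q_i$ on $k-i$ pegs. Its disks are those with $|W(d)|=i$, its length is the total number of their right
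moves, and two of its disks end on the same peg if and only if they do so in $P$. We call $P_j$ the \textit{left blocks}
and $Q_i$ the \textit{right blocks} of $P$. Every disk belongs to exactly one left block and exactly one right block.

\begin{lemma}\label{lem_overlap}
We have $\lambda(d)\leq\rho(d)$ for every disk $d$. If a move of $d$ is both left and right, then it is the only move of
$d$.
\end{lemma}
\begin{proof}
Let $g,h\geq d$ be the disks that realize $\lambda(d)=f(g)$ and $\rho(d)=\ell(h)$. Then $f(d)\leq f(g)$ and
$\ell(h)\leq\ell(d)$. Lemma~\ref{lem_basic}(c) and the equality of cardinalities give
\[
F(g)=F(d),\qquad W(h)=W(d).
\]
Suppose that $\ell(h)<f(g)$. Then $g\neq h$. Reversal of time interchanges the roles of $g$ and $h$, so we may assume
that $h<g$.

By definition, $v(h)\in F(g)=F(d)$. Hence there is a disk $e<d$ with $v(e)=v(h)$ and $\ell(e)<f(d)$. The disk $h$ is
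larger than $e$, so it cannot arrive at their common final peg after the last move of $e$. Therefore
\[
\ell(h)<\ell(e)<f(d).
\]
In particular $h\neq d$, so $d<h$. Now the definition of $W(h)$ gives $u(d)\in W(h)=W(d)$, contrary to
Lemma~\ref{lem_basic}(a). This proves that $\lambda(d)\leq\rho(d)$.

If a move of $d$ at time $t$ is both left and right, then $t=f(g)=\ell(h)$. Only one disk moves at time $t$, so $g=h=d$
and $f(d)=\ell(d)$.
\end{proof}

Let $s(P)$ be the number of disks that move exactly once in $P$. The two lemmas combine into one round of halving.

\begin{corollary}\label{cor_halving}
For every essential play $P$ on $k\geq 2$ pegs and every $L\geq 1$,
\[
E_L(P)\leq s(P)+\sum_{j=0}^{k-2}E_{L-1}(P_j)+\sum_{i=0}^{k-2}E_{L-1}(Q_i).
\]
\end{corollary}
\begin{proof}
Let $P$ have $n$ disks. The two sums equal $2^{L-1}n-\sum_j|P_j|$ and $2^{L-1}n-\sum_i|Q_i|$. By
Lemma~\ref{lem_overlap} we have $\sum_j|P_j|+\sum_i|Q_i|\leq |P|+s(P)$.
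\end{proof}

A left block need not end with a tower even if $P$ does. So we carry out the induction for all essential plays at once.

\begin{theorem}\label{thm_bound}
Let $P$ be an essential play on $k\geq 2$ pegs, and let $r\in\{0,1,2\}$. Suppose that at most $r$ of the two ends of $P$
(its initial and its final configuration) fail to be towers. Then for every $L\geq 0$,
\[
E_L(P)\leq\sum_{t=0}^{L-1}2^tc_k(t+r).
\]
\end{theorem}
\begin{proof}
We use induction on $L$, simultaneously for all $k$ and $r$. For $L=0$ the statement is $E_0(P)\leq 0$. Let $L\geq 1$.
Put $\alpha=0$ if $P$ starts with a tower and $\alpha=1$ otherwise, and define $\beta$ in the same way for the final
configuration. Since $c_k(t)$ is nondecreasing in $t$, we may assume that $r=\alpha+\beta$.

First we bound $s(P)$. Two disks that move exactly once cannot use the same unordered pair of pegs, because the smaller
one would obstruct the move of the larger one. There are $\binom{k}{2}$ pairs in total. If one end of $P$ is a tower,
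then each pair used by such a disk contains the peg of this tower, which leaves $k-1$ pairs. If both ends are towers, at
most one pair is left. In all cases $s(P)\leq c_k(r)$.

Next consider the left blocks. By Lemma~\ref{lem_blocks}, at most $\alpha+1$ ends of $P_j$ fail to be towers. The
induction hypothesis gives
\[
E_{L-1}(P_j)\leq\sum_{t=0}^{L-2}2^tc_{k-j}(t+\alpha+1).
\]
If $\beta=0$, then all sets $F(d)$ are empty, because $F(d)$ consists of final pegs and does not contain $v(d)$. In this
case only the block $P_0$ can have disks, and we use the estimate for $j=0$ alone. If $\beta=1$, we add the estimates for
all $j$ and use \eqref{eq_pascal}. In both cases
\[
\sum_{j=0}^{k-2}E_{L-1}(P_j)\leq\sum_{t=0}^{L-2}2^tc_k(t+r+1).
\]
By reversal of time, the same bound holds for the right blocks. Corollary~\ref{cor_halving} now gives
\[
E_L(P)\leq c_k(r)+2\sum_{t=0}^{L-2}2^tc_k(t+r+1)=\sum_{t=0}^{L-1}2^tc_k(t+r).\qedhere
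\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let a play $P$ transfer a tower of $n$ disks to another peg. Then $P$ is essential, and Theorem~\ref{thm_bound} applies
with $r=0$. For the value of $L$ in Theorem~\ref{thm_main} we get
\[
|P|\geq 2^Ln-\sum_{t=0}^{L-1}2^tc_k(t)=\Phi(k,n).
\]
We saw in Section~2 that Stewart's strategy attains this length.
\end{proof}

\begin{remark}
The left and right blocks can partition the disks in different ways. Put disks $1,3$ on peg $4$ and disks $2,4$ on peg
$3$. Move disk $2$ and then disk $1$ to peg $1$, and after that move disk $4$ and then disk $3$ to peg $2$. The left
blocks have the disks $\{1,2\}$ and $\{3,4\}$, while the right blocks have the disks $\{1,3\}$ and $\{2,4\}$.
\end{remark}

\section{A generalization of Theorem~\ref{thm_main}}\label{sec_general}

The same blocks give an exact answer when the two ends of a play may occupy several pegs. Let
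$p,q\in\{1,2,\ldots,\infty\}$. A play has \textit{type $(p,q)$} if its initial configuration occupies at most $p$ pegs and
its final configuration occupies at most $q$ pegs. Put
\[
I_k^{p,q}=\{(i,j)\in\mathbb{Z}^2: 0\leq i<p,\ \ 0\leq j<q,\ \ i+j\leq k-2\}.
\]
Let $\sigma_k^{p,q}$ be the merge of the lists $\sigma_{k-i-j}$, one for each pair $(i,j)\in I_k^{p,q}$. The number of its
terms not exceeding $2^t$ is
\[
N_k^{p,q}(t)=\sum_{(i,j)\in I_k^{p,q}}c_{k-i-j}(t).
\]

\begin{theorem}\label{thm_general}
Let $k\geq 3$ and $n\geq 1$. The least length of an essential play of type $(p,q)$ with $n$ disks on $k$ pegs is the sum
of the first $n$ terms of $\sigma_k^{p,q}$.
\end{theorem}
\begin{proof}
By \eqref{eq_list}, the lower bound will follow if we show that
\begin{equation}\label{eq_general}
E_L(P)\leq\sum_{t=0}^{L-1}2^tN_k^{p,q}(t)
\end{equation}
for every $L\geq 0$ and every essential play $P$ of type $(p,q)$ on $k\geq 2$ pegs. The set $F(d)$ consists of final pegs
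other than $v(d)$, and $W(d)$ consists of initial pegs other than $u(d)$. Hence
\begin{equation}\label{eq_range}
|W(d)|<p\quad\mbox{and}\quad |F(d)|<q\qquad\mbox{for every disk } d.
\end{equation}
We need a new estimate for the disks that move once.

\begin{lemma}\label{lem_single}
We have $s(P)\leq |I_k^{p,q}|=N_k^{p,q}(0)$.
\end{lemma}
\begin{proof}
The sets $F(d)$ and $W(d)$ are disjoint by Lemma~\ref{lem_basic}(b). Together with Lemma~\ref{lem_basic}(a) and
\eqref{eq_range}, this shows that the pair $(|W(d)|,|F(d)|)$ belongs to $I_k^{p,q}$. Let $d<e$ be two disks that move
exactly once. If $d$ moves before $e$, then $F(d)\subseteq F(e)$ and $v(d)\in F(e)\setminus F(d)$. If $d$ moves after $e$,
then $W(d)\subseteq W(e)$ and $u(d)\in W(e)\setminus W(d)$. So $d$ and $e$ give different pairs.
\end{proof}

We prove \eqref{eq_general} by induction on $L$, for all $k,p,q$ at once. The case $L=0$ is clear. Let $L\geq 1$. The left
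block $P_j$ has type $(p,\infty)$ by Lemma~\ref{lem_blocks}, and it has no disks if $j\geq q$ by \eqref{eq_range}. From
\eqref{eq_pascal} we get
\[
N_{k-j}^{p,\infty}(t)=\sum_{\substack{0\leq i<p\\ i+j\leq k-2}}c_{k-i-j}(t+1),
\qquad\mbox{and so}\qquad
\sum_{\substack{0\leq j<q\\ j\leq k-2}}N_{k-j}^{p,\infty}(t)=N_k^{p,q}(t+1).
\]
Thus the induction hypothesis gives
\[
\sum_{j=0}^{k-2}E_{L-1}(P_j)\leq\sum_{t=0}^{L-2}2^tN_k^{p,q}(t+1).
\]
Since $N_k^{p,q}=N_k^{q,p}$, the right blocks satisfy the same bound. Now \eqref{eq_general} follows from
Corollary~\ref{cor_halving} and Lemma~\ref{lem_single}.

It remains to construct a play of the required length. Suppose that $n_{ij}$ of the first $n$ terms of $\sigma_k^{p,q}$
come from the list indexed by $(i,j)$. The sum of these $n$ terms is then $\sum_{i,j}\Phi(k-i-j,n_{ij})$. Divide the disks
into sets $T_{ij}$ with $|T_{ij}|=n_{ij}$, so that the disks of $T_{i'j'}$ are smaller than those of $T_{ij}$ whenever
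$j'<j$, or $j'=j$ and $i'<i$. Initially put $T_{ij}$ on the peg $k-i$. We will transfer it to the peg $j+1<k-i$. The sets
are handled in the order of increasing $j$, and for each $j$ in the order of decreasing $i$.

When the turn of $T_{ij}$ comes, the sets $T_{i'j'}$ with $j'<j$ have arrived at the pegs $1,\ldots,j$, and the sets
$T_{i'j}$ with $i'<i$ are still on the pegs $k-i+1,\ldots,k$. These are all the disks smaller than those of $T_{ij}$. Hence
the $k-i-j$ pegs $j+1,\ldots,k-i$ are available, and Stewart's strategy transfers $T_{ij}$ in $\Phi(k-i-j,n_{ij})$ moves.
The resulting play is essential and has type $(p,q)$.
\end{proof}

\section{Examples}\label{sec_examples}

\textbf{Moving every disk.} Let $M(k,n)$ be the least length of an essential play with $n$ disks on $k$ pegs, with no
condition on its ends. The lower bounds in \cite{Szegedy,ChenShen,Grosu} come from estimates of this quantity. For $k=3$
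and $k=4$ the following formula is due to Grosu \cite{Grosu}; to our recollection, the general formula is conjectured
there.

\begin{corollary}\label{cor_M}
Let $k\geq 3$. Then $M(k,n)=n$ for $n\leq\binom{k}{2}$, and
\[
M(k,n)=\frac{\Phi(k,n)+2k-1}{4}\qquad\mbox{for } n\geq k-1.
\]
\end{corollary}
\begin{proof}
Two applications of \eqref{eq_pascal} give $N_k^{\infty,\infty}(t)=c_k(t+2)$. So $\sigma_k^{\infty,\infty}$ begins with
$\binom{k}{2}$ ones, and it is obtained from $\sigma_k$ by replacing each of the first $k-1$ terms by $1$ and dividing the
other terms by $4$. The first $k-1$ terms of $\sigma_k$ add up to $2k-3$. By Theorem~\ref{thm_general},
$M(k,n)=k-1+(\Phi(k,n)-2k+3)/4$ for $n\geq k-1$.
\end{proof}

For instance, a tower of $64$ disks needs exactly $1535$, $673$ and $479$ moves on five, six and seven pegs. To move each
of $64$ disks at least once, starting from the most convenient configuration, takes $386$, $171$ and $123$ moves
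respectively.

\vspace{0.2cm}\noindent\textbf{Distances in Hanoi graphs.} For a set of pegs $A\subseteq X$, the words in $A^n$ span a copy
of the Hanoi graph on $|A|$ pegs inside $H_n^{(k)}$.

\begin{corollary}
Let $k\geq 3$, and let $A,B\subset X$ be disjoint sets with $p\geq 1$ and $q\geq 1$ elements. The distance between $A^n$ and
$B^n$ in $H_n^{(k)}$ is the sum of the first $n$ terms of $\sigma_k^{p,q}$.
\end{corollary}
\begin{proof}
Every path from $A^n$ to $B^n$ is an essential play of type $(p,q)$. After renaming the pegs we have $A=\{k-p+1,\ldots,k\}$
and $B=\{1,\ldots,q\}$. The shortest play constructed in the proof of Theorem~\ref{thm_general} is then a path from $A^n$
to $B^n$.
\end{proof}

For $k=5$, $p=2$ and $q=3$, the numbers $N_k^{p,q}(t)$ begin with $6,15,29$. The distances for $6$, $15$ and $29$ disks are
therefore $6$, $24$ and $80$.

\vspace{0.2cm}\noindent\textbf{Contraction in Hanoi Towers groups.} The Hanoi Towers group \cite{GS} acts on sequences
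over $X$. Its generator $a_{(xy)}$ finds the first letter of a sequence that belongs to $\{x,y\}$, if there is one, and
replaces it by the other letter of this pair. In other words, it makes the legal move between the pegs $x$ and $y$. The
state of $a_{(xy)}$ at a finite word is trivial if the word contains $x$ or $y$, and is $a_{(xy)}$ otherwise.

Let $g$ be a word in the generators and let $w=x_1x_2\ldots$ be an infinite sequence over $X$. Denote by $g_n$ the induced
presentation of the state $g|_{x_1\ldots x_n}$ in the sense of \cite{Bondarenko}, with the trivial factors omitted. Thus
$g_n$ is obtained from $g_0=g$ by deleting the letters that move one of the disks $1,\ldots,n$ when $g$ is applied to $w$.

\begin{corollary}
Let $k\geq 3$ and $m\geq 1$. The largest possible number of levels $n\geq 1$ with $g_n\neq g_{n-1}$ as words, taken over all
$g$ of length at most $m$ and all $w$, is $\max\{N: M(k,N)\leq m\}$.
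\end{corollary}
\begin{proof}
We have $g_n\neq g_{n-1}$ exactly when the disk $n$ moves. After deleting the idle disks and the letters that move nothing,
we obtain an essential play of length at most $m$. Conversely, every essential play arises from some $g$ of the same length
and some $w$.
\end{proof}

\vspace{0.2cm}\noindent\textbf{Restricted moves.} In several variants of the game the moves are allowed only along the
edges of a fixed graph on the set of pegs (see \cite{HKP}). Lemmas~\ref{lem_basic} and \ref{lem_overlap} remain valid for
such games, but the bijections in Lemma~\ref{lem_blocks} need not respect the graph. Can the blocks be adapted to find the
shortest solutions when the graph is a path or a star? Do they have an analog for other automaton groups with weak
contracting properties, such as the groups generated by polynomial automata?

\end{document}
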